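\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[myheadings]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}

\title{Singular values of band matrix products, the KPZ equation, and the Airy line ensemble}
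\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study products of $M$ independent random band matrices of width $W$ with independent centered entries, in the regime $M\asymp W^2\to\infty$. We prove that the squared amplitude of a vector evolved by the product converges to the solution of the stochastic heat equation. For complex entries, we prove that the log squared singular values of the $W\times W$ blocks of the product converge, as a process in the position of the block, to the parabolic Airy line ensemble, whatever the limit of $M/W^2$. The two limits combine into an exact coupling of the narrow wedge KPZ equation, at any finite time, with the Airy line ensemble. It follows that the KPZ equation converges to the Airy$_2$ process at the optimal rate $t^{-1/3}$. The proofs use a self-duality of Gram matrices and an exact solution for products of triangular Gaussian matrices, which also gives the Airy limit at fixed bandwidth.
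\end{abstract}

\maketitle

\section{Introduction}

Consider a product of independent random matrices
\[ Y(M):=X(M)\cdots X(1). \]
If the factors are $N\times N$ and of mean field type, the largest log singular values pass from Airy statistics to Gaussian fluctuations at $M\asymp N$. This transition was found for Ginibre factors in \cite{ABK,LWW}. Ahn \cite{Ahn} proved that the critical limit is universal in a large class of right unitarily invariant factors, and identified it with the edge of Brownian motion on $\mathsf{GL}(N,\C)$.

A classical reason to study such products is that they model the growth of perturbations in chaotic dynamics. In a spatially extended system the factors are banded, since they couple only nearby sites. For this case Pikovsky, Kurths and Politi \cite{PK,PP} predicted that the log amplitude of a perturbation is a growing interface in the Kardar--Parisi--Zhang (KPZ) class. If the entries are positive, this is a statement about directed polymers. If they are centered, the sum over paths involves cancellations, and we know of no earlier proof of the prediction or determination of the singular values.

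In this paper we address both questions for band matrices with general entries and large bandwidth. The answers also yield a new theorem on the KPZ equation itself.

\subsection{The KPZ equation and the Airy line ensemble}

\begin{definition}
For $\beta\in\{1,2\}$ and a finite positive measure $\nu$ on $\R$, let $\cZ$ be the mild It\^o solution of the \emph{stochastic heat equation}
\begin{equation}\label{eq:she}
\partial_t\cZ=\tfrac12\partial_x^2\cZ+\sqrt{2/\beta}\,\cZ\dot{\mathcal W},\qquad \cZ(0,\cdot)=\nu,
\end{equation}
where $\dot{\mathcal W}$ is space-time white noise. Then $\log\cZ$ is the Hopf--Cole solution of the KPZ equation. The \emph{narrow wedge solution} is the case $\beta=2$, $\nu=\delta_0$.
\end{definition}

\begin{definition}
The \emph{Airy line ensemble} $\cA=(\cA_1>\cA_2>\cdots)$ is the stationary family of continuous curves whose correlation functions are determinantal with the extended Airy kernel \cite{PS,CH14}. Its top curve is the Airy$_2$ process. For $t>0$ put $c_t:=(t/2)^{1/3}$ and
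\[ \cH_j(t,x):=c_t\,\cA_j\Big(\frac{x}{2c_t^2}\Big)-\frac{x^2}{2t}-\frac t{24}. \]
\end{definition}

The one-point formula for the narrow wedge solution \cite{ACQ,SS} was rewritten by Borodin and Gorin \cite{BG} as
\begin{equation}\label{eq:bg}
\E\, e^{-u\cZ(t,x)}=\E\prod_{j\ge1}\frac1{1+ue^{\cH_j(t,x)}},\qquad u\ge0.
\end{equation}
This identity was found by computing both sides, and it concerns a single point $x$. We do not use it below; it is a consequence of our results.

\subsection{Main results}

All limits in the following setting are taken as $W\to\infty$.

\begin{definition}\label{def:band}
Let $s=s_W$ be a probability distribution on $\Z$ with mean $\mu$ and variance $W^2$, such that
\begin{equation}\label{eq:profile}
\sum_a|s(a+1)-s(a)|\le C/W,\qquad \sum_a|a-\mu|^3s(a)\le CW^3.
\end{equation}
A \emph{band ensemble} with profile $s$ is a sequence of matrices
\[ X(m)_{ab}=\sqrt{s(a-b)}\,\omega_{m,a,b},\qquad a,b\in\Z,\quad m\ge1, \]
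where the $\omega_{m,a,b}$ are independent and satisfy $\E\omega=0$, $\E|\omega|^2=1$ and $\E|\omega|^6\le C$. They are either real ($\beta=1$, $\F=\R$), or complex with $\E\omega^2=0$ ($\beta=2$, $\F=\C$). The constant $C$ does not depend on $W$.
\end{definition}

The uniform distribution on an interval is an admissible profile. For $u\in\ell^2(\Z)$ independent of $X(m)$, the series defining $X(m)u$ converge almost surely and $\E\|X(m)u\|^2=\E\|u\|^2$, so $Y(M)$ is well defined. Let $I(t,x)$ be the set of $\lfloor W\rfloor$ consecutive integers starting at $\lfloor\mu\lfloor tW^2\rfloor+xW^2\rfloor$.

\begin{theorem}\label{thm:vector}
Consider a real or complex band ensemble. Let $u=u_W\in\ell^2(\Z;\F)$ be deterministic, and suppose that $\sum_a|u(a)|^2\delta_{a/W^2}$ converges weakly to $\nu$. Then
\[ W\sum_{a\in I(t,x)}\big|\big(Y(\lfloor tW^2\rfloor)u\big)(a)\big|^2,\qquad t>0,\ x\in\R, \]
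converges in finite dimensional distributions to the solution $\cZ(t,x)$ of \eqref{eq:she}.
\end{theorem}

Our main theorem describes the singular values. No normalization is needed.

\begin{theorem}\label{thm:main}
Consider a complex band ensemble and fix $t>0$. Let $y_1(x)\ge y_2(x)\ge\cdots$ be the squared singular values of the block of $Y(\lfloor tW^2\rfloor)$ with rows $I(t,x)$ and columns $I(0,0)$. Then
\[ \big(\log y_j(x)\big)_{j\ge1,\,x\in\R}\longrightarrow\big(\cH_j(t,x)\big)_{j\ge1,\,x\in\R} \]
in finite dimensional distributions.
\end{theorem}

Applying a block to an independent Gaussian vector links the two theorems. In the limit we obtain that \eqref{eq:bg} holds \emph{conditionally on the whole line ensemble}.

\begin{theorem}\label{thm:coupling}
For every $t>0$ there is a coupling of the narrow wedge solution $\cZ(t,\cdot)$ with $\cA$ such that, for every $x\in\R$ and $u\ge0$, almost surely
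\begin{equation}\label{eq:conditional}
\E\big[e^{-u\cZ(t,x)}\,\big|\,\cA\big]=\prod_{j\ge1}\frac1{1+ue^{\cH_j(t,x)}}.
\end{equation}
That is, given $\cA$, the variable $\cZ(t,x)$ is distributed as $\sum_je^{\cH_j(t,x)}\se_j$, where the $\se_j$ are independent standard exponential variables.
\end{theorem}

\begin{corollary}\label{cor:rate}
Let $\mathfrak h_t(\tau):=c_t^{-1}\big(\log\cZ(t,2c_t^2\tau)+t/24\big)$. In the coupling of Theorem \ref{thm:coupling}, for all $p\ge1$ and $t\ge2$,
\[ \sup_{\tau\in\R}\big\|\mathfrak h_t(\tau)-\big(\cA_1(\tau)-\tau^2\big)\big\|_{L^p}\le C_p\,t^{-1/3}. \]
For each $\tau$, the variable $c_t(\mathfrak h_t(\tau)-\cA_1(\tau)+\tau^2)$ converges to $\log\se_1$ in distribution and in all moments as $t\to\infty$. In particular, no coupling achieves a smaller order than $t^{-1/3}$.
\end{corollary}

The limit in Theorem \ref{thm:main} is identified through a solvable model, for which the bandwidth may also stay fixed. Let $T(1),T(2),\ldots$ be independent lower triangular matrices indexed by $\Z_{>0}$, with independent standard complex Gaussian entries on and below the diagonal. Let $\lambda_1(m,n)\ge\cdots\ge\lambda_n(m,n)$ be the log squared singular values of the top left $n\times n$ corner of $T(m)\cdots T(1)$. With $\psi=\Gamma'/\Gamma$ and $\theta>0$, set
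\[ n_0:=m\theta^2\psi'(1+\theta),\qquad \sigma:=\Big(\frac m\theta\sum_{j\ge1}\frac j{(\theta+j)^3}\Big)^{1/3}. \]

\begin{theorem}\label{thm:triangular}
Let $m\theta\to\infty$ with $\theta$ bounded away from $0$. Let $n_1,\ldots,n_r$ be integers such that $(n_i-n_0)/(2\sigma^2\theta^2)\to\tau_i$, where the $\tau_i$ are distinct. Then
\[ \frac{\lambda_j(m,n_i)-m\psi(1+\theta)-n_i/\theta}{\sigma}\longrightarrow\cA_j(\tau_i)-\tau_i^2 \]
in distribution, jointly in $i$ and $j$. If $\theta$ is fixed, the case $j=1$ also holds with $\lambda_1(m,n_i)$ replaced by $\log|(T(m)\cdots T(1))_{n_i1}|^2$.
\end{theorem}

The complex Gaussian band ensemble with profile $s(a)=(1-q)q^a\1[a\ge0]$, $0<q<1$, will be called the \emph{geometric ensemble}. It can be realized so that
\begin{equation}\label{eq:gauge}
Y(m)_{ab}=(1-q)^{m/2}q^{(a-b)/2}\,\big(T(m)\cdots T(1)\big)_{ab},\qquad a,b\ge1.
\end{equation}
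Thus at every fixed bandwidth its log amplitudes have fluctuations of order $m^{1/3}$, correlation length $m^{2/3}$, and an Airy$_2$ limit.

\subsection{Discussion}

In the mean field setting of \cite{Ahn}, the limit changes with $M/N$, and its curves separate linearly in time. Theorem \ref{thm:main} shows that with a spatial direction there is no such transition. The limit is the Airy line ensemble for all $t$, and only its scale changes. The crossover from Gaussian to Tracy--Widom fluctuations in the KPZ equation comes entirely from the weights $\se_j$. For small $t$ many singular values contribute to $\sum_je^{\cH_j}\se_j$, and for large $t$ only the largest does.

The work closest to Theorem \ref{thm:coupling} is that of Gorin and Sodin \cite{GS}. They read \eqref{eq:bg} as an equality in law between $\cZ(t,x)$ and $\sum_je^{\cH_j}\se_j$, and realized this one-point law through high powers of a Wigner matrix. Discrete one-point identities of the same kind are in \cite{Bor}. Convergence of the KPZ equation to the Airy$_2$ process is due to Quastel and Sarkar \cite{QS} and Vir\'ag \cite{Vir}; see \cite{AH,Wu} for extensions. To our knowledge, neither an exact coupling at finite time nor a multi-point rate of convergence was known. Note that $\cH$ is not the KPZ line ensemble of \cite{CH16}, whose curves can cross.

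Theorem \ref{thm:vector} is an analogue, for signed weights, of the intermediate disorder limit of polymers \cite{AKQ}. In the triangular model, the partial sums of squared moduli along the first column of the product obey the recursion of the strict-weak polymer with exponential weights. One-point asymptotics for that polymer are in \cite{CSS,OO}.

\subsection{Further directions}

We do not treat general entries at fixed bandwidth, a question akin to the universality problem for directed polymers. We also do not identify the limiting singular values for real entries, or the joint law of the weights $\se_j$ at different points $x$. On a ring of $N\asymp W^2$ sites, we expect the largest singular values of the whole product to converge to a family of ensembles which recovers the limit of \cite{Ahn} as $N/W^2\to0$.

\subsection{Method}

We evolve $k$ vectors at once and record their local $k\times k$ Gram matrices. These approximately solve a matrix stochastic heat equation, formally
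\[ \partial_tF=\tfrac12\partial_x^2F+F^{1/2}\,\dot{\mathcal W}\,F^{1/2} \]
with Hermitian white noise. Such an equation appears in the physics literature \cite{KL}, and related matrix polymers are studied in \cite{ABO}. We never construct its solutions. Instead we show that it is self-dual, and adapt the duality argument of Mytnik \cite{Myt} to compare any two approximations directly.

For Gaussian initial vectors and large $k$, the Gram matrix determines the largest singular values. This principle goes back to Olshanski and Vershik \cite{OV}. For mean field products, Gram matrices and their infinite rank limits are studied in \cite{HN,LNR,AM}.

It then suffices to solve one model. The triangular product is a Ginibre product tilted by a generalized power function, the function underlying the spherical transform in \cite{Ahn}. For one factor, the resulting law of the singular values is known \cite{Che,FW}, and a Brownian analogue of the tilt is in \cite{BJ}. The ensemble is of derivative type (see \cite{CZ}), and its corners form a determinantal process.

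\subsection{Organization}

Section \ref{sec:triangular} solves the triangular model and proves Theorem \ref{thm:triangular}. Section \ref{sec:duality} establishes the duality, and Section \ref{sec:gram} shows that it applies to band ensembles. The remaining theorems are proved in Section \ref{sec:proofs}.

\section{Products of Triangular Gaussian Matrices}\label{sec:triangular}

We first compute the joint law of the $\lambda_j(m,n)$ for fixed $m$, and then its asymptotics. For $j\in\Z$ define
\[ \Psi_j(\lambda):=\frac1{2\pi\bi}\int\Gamma(1+w)^mw^je^{-\lambda w}\,dw,\qquad
\Phi_j(\lambda):=\frac1{2\pi\bi}\oint\frac{e^{\lambda z}}{\Gamma(1+z)^mz^{j+1}}\,dz. \]
Here $w$ runs upward along a vertical line in the right half plane, and $z$ runs counterclockwise along a circle centered at $0$.

\begin{proposition}\label{prop:density}
For each $N$, the array $(\lambda_j(m,n))_{1\le j\le n\le N}$ has density proportional to
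\[ \det\big[\Psi_{l-1}(\lambda_j(m,N))\big]_{j,l=1}^N \]
on the set where $\lambda_j(m,n+1)\ge\lambda_j(m,n)\ge\lambda_{j+1}(m,n+1)$ for all $j\le n<N$.
\end{proposition}

\begin{proposition}\label{prop:kernel}
The points $(n,\lambda_j(m,n))$ form a determinantal process with kernel
\begin{multline}\label{eq:kernel}
K(n_1,\lambda_1;n_2,\lambda_2)=-\frac{(\lambda_2-\lambda_1)^{n_2-n_1-1}}{(n_2-n_1-1)!}\1[n_2>n_1,\ \lambda_2>\lambda_1]\\
+\frac1{(2\pi\bi)^2}\oint dz\int dw\,\frac{\Gamma(1+w)^mw^{n_1}e^{-\lambda_1w}}{\Gamma(1+z)^mz^{n_2}e^{-\lambda_2z}}\,\frac1{w-z},
\end{multline}
where the line lies to the right of the circle.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Corners of lower triangular matrices multiply, so we work with $N\times N$ matrices. Write $P_{[n]}$ for the $n\times n$ corner of $P$.

An $N\times N$ complex Ginibre matrix factors as $LU$, with $U$ unitary and $L$ lower triangular with positive diagonal. By Bartlett's decomposition the entries of $L$ are independent, standard complex Gaussian below the diagonal, and $L_{jj}^2$ is Gamma distributed with shape $N-j+1$. Absorbing each unitary factor into the next Ginibre matrix shows the following. If $L=L(m)\cdots L(1)$ is a product of independent Bartlett factors, then $P=LL^*$ has the law of $GG^*$, where $G$ is a product of $m$ Ginibre matrices.

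The law of $P$ is therefore invariant under unitary conjugation. By \cite{AKW}, its eigenvalues have density proportional to $\prod_{i<j}(y_i-y_j)\det[f_l(y_j)]$, where
\[ f_l(y)=\frac1{2\pi\bi}\int\Gamma(v)^{m-1}\Gamma(v+l-1)y^{-v}\,dv,\qquad 1\le l\le N. \]
Given these eigenvalues, those of $P_{[1]},\ldots,P_{[N-1]}$ are uniform on the interlacing polytope, whose volume is proportional to $\prod_{i<j}(y_i-y_j)$ \cite{Bar}. So the whole array has density proportional to $\det[f_l(y_j)]$, evaluated on the top row.

By absorbing diagonal unitary matrices in the same way, we may replace the diagonal entries of each $T(i)$ by their moduli. The law of $T(i)$ then has density proportional to
\[ \chi(L):=\prod_{j=1}^NL_{jj}^{-2(N-j)}=\prod_{n=1}^{N-1}\det\big((LL^*)_{[n]}\big)^{-1} \]
with respect to the law of a Bartlett factor. Since $\chi$ is multiplicative, the same relation holds between the two products. As $(LL^*)_{[n]}=L_{[n]}L_{[n]}^*$, tilting by $\chi$ turns Lebesgue measure $dy$ on the rows $n<N$ into $dy/y=d\lambda$. On the top row, the substitution $v=1+w$ shows that the functions $e^\lambda f_l(e^\lambda)$ span the same space as $\Psi_0,\ldots,\Psi_{N-1}$.
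\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
This is the Eynard--Mehta computation for interlacing arrays, as in \cite[Lemma 3.4]{BFPS}. We have $\Phi_j=0$ for $j<0$, $\Phi_0=1$, $\Phi_j'=\Phi_{j-1}$ and $\int_\lambda^\infty\Psi_j=\Psi_{j-1}(\lambda)$. For $j\ge0$ and $|z|<1$ we have $\int\Psi_j(\lambda)e^{\lambda z}d\lambda=\Gamma(1+z)^mz^j$. Hence $\int\Psi_j\Phi_l=\1[j=l]$ for $j,l\ge0$.

Let $f$ be bounded with compact support in $\{1,\ldots,N\}\times\R$. To compute $\E\prod_{n,j}(1+f(n,\lambda_j(m,n)))$, integrate out the rows $n=1,\ldots,N-1$ in turn. Integrating a determinant of $n$ functions over an interlacing row gives the determinant formed by their antiderivatives, chosen arbitrarily, together with the constant $1$. We take $\Phi_{j+1}$ as the antiderivative of $\Phi_j$, and integrate from $-\infty$ every term which contains a factor $f$. Andr\'eief's identity on the top row then gives
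\[ \det\Big[\1[k=l]+\big(\Psi^k,\,f(1-\cI f)^{-1}\Phi^l\big)\Big]_{k,l=1}^N. \]
Here $\Psi^k(n,\lambda)=\Psi_{n-k}(\lambda)$ and $\Phi^l(n,\lambda)=\Phi_{n-l}(\lambda)$, and the pairing sums over $n$ and integrates over $\lambda$. The operator $\cI$ maps level $n_1$ to each level $n_2>n_1$ by integrating $n_2-n_1$ times from $-\infty$.

Since $\cI$ is strictly triangular in the level, $\det(1-\cI f)=1$. The expression above therefore equals the Fredholm determinant $\det(1+(\sum_l\Phi^l\otimes\Psi^l-\cI)f)$. The transpose of this kernel is \eqref{eq:kernel}, because
\[ \sum_{l=1}^{n_2}\frac{w^{n_1-l}}{z^{n_2-l+1}}=\frac{w^{n_1}}{z^{n_2}}\,\frac{1-(z/w)^{n_2}}{w-z}, \]
and the term containing $(z/w)^{n_2}$ has no pole inside the circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triangular}]
Since $\theta$ is bounded below, $n_0\asymp m\theta$ and $\sigma^3\asymp m/\theta^2$. Hence $\sigma\theta\to\infty$ and $n_i\sim n_0$. For $(n,\tau)=(n_i,\tau_i)$ and $\xi\in\R$, put
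\[ \lambda=m\psi(1+\theta)+n/\theta+\sigma\xi,\qquad S(z)=m\log\Gamma(1+z)+n\log z-\lambda z. \]
Then $S'(\theta)=-\sigma\xi$, $S''(\theta)=-(2\tau+o(1))\sigma^2$ and $S'''(\theta)=(2+o(1))\sigma^3$. Also $S^{(4)}(z)=O(\sigma^3/\theta)$ for $|z-\theta|\le\theta/2$. Thus
\begin{equation}\label{eq:cubic}
S(\theta+v/\sigma)-S(\theta)=v^3/3-\tau v^2-\xi v+o(1)
\end{equation}
locally uniformly in $v\in\C$, with an error independent of $\xi$.

Let $R=1+\max_i|\tau_i|$ and $r_\pm=\theta\pm R/\sigma$, and restrict $\xi$ to a half line $[\xi_0,\infty)$. By \eqref{eq:cubic}, eventually
\[ S''(r_+)\ge\sigma^2,\qquad S''(r_-)\le-\sigma^2,\qquad S'(r_-)\le C\sigma. \]
In \eqref{eq:kernel} we use the line $\operatorname{Re}w=r_+$ and the circle $|z|=r_-$.

On the line, write $r=r_+$. The product formula for $\Gamma$, and the inequality $1+\alpha x\ge(1+x)^\alpha$ for $\alpha\in[0,1]$, give
\[ \big|e^{S(r+\bi y)-S(r)}\big|=\Big(1+\frac{y^2}{r^2}\Big)^{n/2}\prod_{j\ge1}\Big(1+\frac{y^2}{(r+j)^2}\Big)^{-m/2}
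\le\Big(1+\frac{y^2}{r^2}\Big)^{-r^2S''(r)/2}\le\frac1{1+\sigma^2y^2/2}. \]
On the circle, write $r=r_-$, $z=re^{\bi\varphi}$ with $|\varphi|\le\pi$, and $d=r-\operatorname{Re}z$. Then $|z+j|^2=(r+j)^2-2jd$. The product formula and $-\log(1-x)\ge x$ give
\[ \log|\Gamma(1+z)|-\log\Gamma(1+r)\ge-d\big(\psi(1+r)+r\psi'(1+r)\big). \]
Therefore
\[ \operatorname{Re}S(z)-S(r)\ge-d\big(S'(r)+rS''(r)\big)\ge\tfrac12dr\sigma^2\ge(\sigma r\varphi/\pi)^2. \]
Finally, $|w-z|\ge2R/\sigma$ on these contours.

Multiply $K$ by the Jacobian $\sigma$ and by the conjugating factor $\theta^{n_2-n_1}e^{-\theta(\lambda_2-\lambda_1)}$. The first term of \eqref{eq:kernel} becomes a rescaled Gamma density, to which Stirling's formula applies. The bounds above justify dominated convergence in the second term. The kernel thus converges, locally uniformly in $\xi_1,\xi_2$, to
\[ -\frac{\1[\tau_2>\tau_1]}{\sqrt{4\pi(\tau_2-\tau_1)}}e^{-\frac{(\xi_2-\xi_1)^2}{4(\tau_2-\tau_1)}}
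+\frac1{(2\pi\bi)^2}\int_{-R+\bi\R}dz\int_{R+\bi\R}dw\,\frac{e^{w^3/3-\tau_1w^2-\xi_1w}}{e^{z^3/3-\tau_2z^2-\xi_2z}}\,\frac1{w-z}. \]
Writing $(w-z)^{-1}=\int_0^\infty e^{-v(w-z)}dv$ turns the double integral into a conjugate of
\[ \int_0^\infty e^{-v(\tau_1-\tau_2)}\Ai(\xi_1+\tau_1^2+v)\Ai(\xi_2+\tau_2^2+v)\,dv. \]
For $\tau_2>\tau_1$, the Gaussian term subtracts the same integral over all of $\R$. So the limit is the extended Airy kernel in the variables $\xi+\tau^2$, up to conjugation.

This proves vague convergence in distribution of the point processes. The same bounds show that the rescaled one-point function is at most $Ce^{-2R\xi}$ for $\xi\ge\xi_0$. No points escape to $+\infty$, and so the largest points converge jointly.

For the last assertion, note that the first column of $T(1)$ is a standard Gaussian vector. Multiplying it by $T(m-1)\cdots T(2)$ and then by the $n$th row of $T(m)$ gives
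\[ |(T(m)\cdots T(1))_{n1}|^2=\se_0\sum_{j=1}^ne^{\lambda'_j(n)}\se_j. \]
Here the $\lambda'_j(n)$ belong to the product $T(m-1)\cdots T(2)$, and $\se_0,\ldots,\se_n$ are standard exponential variables depending on $n$. The logarithm differs from $\lambda'_1(n)$ by $O(\log n)$ in probability, whereas $\sigma\asymp m^{1/3}$. Now apply the first assertion with $m-2$ factors.
\end{proof}

\section{Approximate Solutions and Duality}\label{sec:duality}

This section isolates the properties which make two discretizations of the matrix heat equation agree in law. From now on
\[ h:=W^{-2},\qquad t_n:=(n+1)h. \]
Fix $k\ge1$, and let $\cP$ be the cone of $k\times k$ positive semidefinite matrices over $\F$. We write $|\cdot|$ for the trace norm and $\|\cdot\|_p$ for the $L^p$ norm in probability. We put $\langle F,\phi\rangle=\int\tr(F\phi)\,dx$, and use the same notation when $\phi$ is a measure. Constants may depend on $k$, on a time horizon, and on the initial mass. Set
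\[ \Lambda(F,\phi):=e^{-\langle F,\phi\rangle}\Big(-\frac12\langle F,\phi''\rangle+\frac1\beta\int\tr(F\phi F\phi)\,dx\Big). \]

\begin{definition}\label{def:approx}
Let $\nu$ be a finite $\cP$-valued measure. A family of random functions $F_n:\R\to\cP$, $n\ge0$, depending on $W$, is an \emph{approximate solution started from $\nu$} if $F_0(x)dx\to\nu$ weakly in probability, and the following hold on every bounded range of $t_n$.
\begin{enumerate}[(i)]
\item $\big\|\int|F_n|\big\|_3\le C$, $\ \sup_x\|F_n(x)\|_3^2\le Ct_n^{-1}$, and $\int\|F_n(x)\|_3^2\,dx\le Ct_n^{-1/2}$.
\item For each $\delta>0$,
\[ \lim_{\e\to0}\limsup_{W\to\infty}\ \sup_{t_n\ge\delta}\ \sup_{|x-x'|\le\e}\|F_n(x)-F_n(x')\|_2=0. \]
\item There are $\kappa_n\ge0$ with $\sum_n\kappa_n\to0$ such that, for every $\phi\in C_b^3(\R;\cP)$,
\[ \big|\E e^{-\langle F_{n+1},\phi\rangle}-\E e^{-\langle F_n,\phi\rangle}-h\,\E\Lambda(F_n,\phi)\big|\le\kappa_n(1+\|\phi\|_{C^3})^3. \]
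\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:duality}
Let $F$ and $G$ be approximate solutions started from $\nu$ and $\nu'$. If $Mh\to t>0$, then
\[ \E e^{-\langle F_M,\nu'\rangle}-\E e^{-\langle G_M,\nu\rangle}\to0. \]
\end{proposition}

\begin{lemma}\label{lem:she}
For $k=1$, the solution of \eqref{eq:she} gives an approximate solution $F_n=\cZ(t_n,\cdot)$ started from $\nu$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:duality}]
Take $F$ and $G$ independent. Let a superscript $\e$ denote convolution with a smooth even probability density supported in $[-\e,\e]$, and put
\[ J(n,l):=\E e^{-\langle F_n,G_l^\e\rangle}=\E e^{-\langle G_l,F_n^\e\rangle}. \]
Apply (iii) to $F$ with $\phi=G_l^\e$, conditionally on $G$, and to $G$ with $\phi=F_n^\e$, conditionally on $F$. By (i), the $C^3$ norms of these test functions have third moments at most $C_\e$. The terms with second derivatives coincide. Subtracting, we get
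\[ |J(n+1,l)-J(n,l+1)|\le h\,D(n,l)+C_\e(\kappa_n^F+\kappa_l^G), \]
where
\[ D(n,l):=\E\int\big|\tr(F_nG_l^\e F_nG_l^\e)-\tr(F_n^\e G_lF_n^\e G_l)\big|\,dx. \]

Sum over $n+l=M-1$. By independence and (i),
\[ D(n,l)\le C\min\big(t_n^{-1}t_l^{-1/2},\,t_n^{-1/2}t_l^{-1}\big)\le C(t_nt_l)^{-1/2}. \]
So the terms with $\min(t_n,t_l)<\delta$ contribute at most $C\sqrt\delta$, uniformly in $\e$. For the other terms, compare both traces with $\tr(F_nG_lF_nG_l)$. Independence, Cauchy--Schwarz and (i) give
\[ D(n,l)\le C_\delta\sup_x\big(\|F_n^\e(x)-F_n(x)\|_2+\|G_l^\e(x)-G_l(x)\|_2\big). \]
It follows from (ii) that $\lim_{\e\to0}\limsup_W|J(M,0)-J(0,M)|=0$.

For fixed $\e$, we have $G_0^\e\to(\nu')^\e$ uniformly in probability. Hence $J(M,0)=\E e^{-\langle F_M^\e,\nu'\rangle}+o(1)$. By (ii), replacing $F_M^\e$ by $F_M$ causes an error which vanishes as $W\to\infty$ and then $\e\to0$. The same argument applies to $J(0,M)$.
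\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:she}]
Let $p_t$ be the heat kernel. We use standard facts \cite{BC,CD}: $\cZ\ge0$, the field $\cZ(t,x)$ is continuous in $L^3$ on $t>0$, and $\|\cZ(t,x)\|_3\le C(p_t*\nu)(x)$ for bounded $t$. These give (i). They also give (ii), since $p_t*\nu$ vanishes at infinity. For bounded continuous $\phi$, the variable $\langle\cZ(h,\cdot),\phi\rangle$ has mean $\langle p_h*\nu,\phi\rangle$ and variance $O(\sqrt h)$, which gives the initial condition.

By It\^o's formula, $\frac d{dr}\E e^{-\langle\cZ(r,\cdot),\phi\rangle}=\E\Lambda(\cZ(r,\cdot),\phi)$. By dominated convergence, $r\mapsto\cZ(r,\cdot)$ is continuous in $L^3(\Omega;L^1\cap L^2)$ for $r>0$. H\"older's inequality and (i) then give
\[ \big|\E\Lambda(\cZ(r,\cdot),\phi)-\E\Lambda(\cZ(r',\cdot),\phi)\big|\le\varpi(r,r')(1+\|\phi\|_{C^3})^3. \]
Here $\varpi$ is continuous, vanishes on the diagonal, and is $O(\min(r,r')^{-1/2})$. So (iii) holds with $\kappa_n=\int_{t_n}^{t_{n+1}}\varpi(r,t_n)\,dr$.
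\end{proof}

\section{Gram Matrices of Band Products}\label{sec:gram}

We now show that every band ensemble produces approximate solutions. Let $U_0$ be a deterministic $\Z\times k$ array over $\F$ with square summable columns, and let $U_n=Y(n)U_0$. In terms of the rows $U_n(a)$, define
\[ Q_n(a):=U_n(a)^*U_n(a),\qquad \Sigma_n:=s*Q_n,\qquad F_n(x):=W^2\,\Sigma_n\big(\lfloor W^2x+\mu(n+1)\rfloor\big). \]

\begin{definition}
A \emph{window at $a_W\in\R$} is a probability distribution $\alpha=\alpha_W$ on $\Z$ such that $\max\alpha\to0$ and $\alpha(\{a:|a-a_W|>\e W^2\})\to0$ for every $\e>0$.
\end{definition}

\begin{proposition}\label{prop:gram}
If $\sum_aQ_0(a)\delta_{ha}\to\nu$ weakly, then $F$ is an approximate solution started from $\nu$. If moreover $Mh\to t>0$ and $\alpha$ is a window at $\mu M+W^2x$, then
\begin{equation}\label{eq:window}
\Big\|W^2\sum_a\alpha(a)Q_M(a)-F_{M-1}(x)\Big\|_2\to0.
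\end{equation}
\end{proposition}

\begin{corollary}\label{cor:compare}
Let $F$ and $\widetilde F$ be any two approximate solutions started from the same $\nu$, and let $Mh\to t>0$. For $x_1,\ldots,x_r\in\R$ and bounded continuous $f$,
\[ \E f\big(F_M(x_1),\ldots,F_M(x_r)\big)-\E f\big(\widetilde F_M(x_1),\ldots,\widetilde F_M(x_r)\big)\to0. \]
\end{corollary}

We need one estimate on the convolution powers $s_j:=s^{*j}$.

\begin{lemma}\label{lem:walk}
We have $s_j(a)\le C/(W\sqrt j)$ for $j\ge1$, and $|s_j(a+1)-s_j(a)|\le C/(W^2j)$ for $j\ge3$.
\end{lemma}

\begin{proof}
The first condition in \eqref{eq:profile} gives the case $j=1$. By summation by parts, it also gives $|\hat s(v)|\le C/(W|v|)$ for $|v|\le\pi$. In particular $|\hat s(v)|\le1/2$ for $C_0/W\le|v|\le\pi$. For smaller $v$, use $1-|\hat s(lv)|^2\le l^2(1-|\hat s(v)|^2)$ with $l=\lceil C_0/(W|v|)\rceil$. Together these yield $|\hat s(v)|^2\le(1+cW^2v^2)^{-1}$ on $[-\pi,\pi]$. Fourier inversion completes the proof.
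\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gram}]
The convergence $F_0(x)dx\to\nu$ holds because the profile has standard deviation $o(W^2)$. Given the first $n$ factors, the matrices $Q_{n+1}(a)$, $a\in\Z$, are independent with means $\Sigma_n(a)$. Put $\eta_{n+1}=Q_{n+1}-\Sigma_n$. The sixth moment assumption and the Marcinkiewicz--Zygmund inequality give
\begin{equation}\label{eq:noise}
\|Q_{n+1}(a)\|_3+\|\eta_{n+1}(a)\|_3\le C\|\Sigma_n(a)\|_3.
\end{equation}
Iterating the definitions,
\begin{equation}\label{eq:mild}
\Sigma_n=s_{n+1}*Q_0+\sum_{l=0}^{n-1}s_{n-l}*\eta_{l+1}.
\end{equation}
The $\eta_l(a)$, ordered first by $l$ and then by any enumeration of $\Z$, are martingale differences. We repeatedly use the inequality $\|\sum d_i\|_3^2\le C\sum\|d_i\|_3^2$ for martingale differences, which follows from those of Burkholder and Minkowski.

\smallskip\noindent\emph{Property (i).} Let $A_n=\sum_a\|\Sigma_n(a)\|_3^2$ and $A_n'=\sup_a\|\Sigma_n(a)\|_3^2$. By \eqref{eq:noise} and \eqref{eq:mild},
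\begin{equation}\label{eq:recursion}
\|\Sigma_n(a)\|_3^2\le2|(s_{n+1}*Q_0)(a)|^2+C\sum_{l<n}\sum_bs_{n-l}(a-b)^2\|\Sigma_l(b)\|_3^2.
\end{equation}
Summing over $a$ and using Lemma \ref{lem:walk},
\[ A_n\le\frac C{W\sqrt{n+1}}+\frac CW\sum_{l<n}\frac{A_l}{\sqrt{n-l}}. \]
Iterate this once and apply Gronwall's inequality. For $n=O(W^2)$ we obtain
\begin{equation}\label{eq:A}
A_n\le\frac C{W\sqrt{n+1}},\qquad\sum_{l\le n}A_l\le C.
\end{equation}
Next split the sum in \eqref{eq:recursion} at $l=n/2$. This gives
\[ A_n'\le\frac C{W^2(n+1)}\Big(1+\sum_{l<n/2}A_l\Big)+\frac CW\sum_{n/2\le l<n}\frac{A_l'}{\sqrt{n-l}}. \]
The same iteration, applied to $W^2(n+1)A_n'$, shows that $A_n'\le C/(W^2(n+1))$. Finally, the total mass $\sum_a\tr\Sigma_n(a)$ is a martingale whose squared $L^3$ norm is at most $C(1+\sum_{l<n}A_l)$. After rescaling, these are the three bounds in (i).

\smallskip\noindent\emph{Property (ii).} Let $t_n\ge\delta$, $|x-x'|\le\e$ and $0<\rho<\delta/2$. Take the difference of \eqref{eq:mild} at the two corresponding sites. For the initial term and the terms with $n-l\ge\rho W^2$, use the gradient bound of Lemma \ref{lem:walk} and \eqref{eq:A}. For the remaining terms, use $\sum_bs_j(b)^2\le C/(W\sqrt j)$ and the bound on $A_l'$. For large $W$ we get
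\[ \|F_n(x)-F_n(x')\|_2^2\le C\rho^{-2}(\e+h)^2+C\delta^{-1}\sqrt\rho. \]
Letting $W\to\infty$, $\e\to0$ and $\rho\to0$ in this order proves (ii).

\smallskip\noindent\emph{Property (iii).} Let $K=\|\phi\|_{C^3}$. Define
\[ \widetilde\phi(x):=\sum_bs(b)\phi\big(x+h(b-\mu)\big)=\phi(x)+\tfrac h2\phi''(x)+O(h^{3/2}K), \]
where the expansion uses \eqref{eq:profile}. Let $\phi_a$ be the average of $\widetilde\phi$ over the cell $\{x:\lfloor W^2x+\mu(n+1)\rfloor=a\}$. Then $\langle F_{n+1},\phi\rangle-\langle F_n,\phi\rangle=D'+D''$, where
\[ D'=\langle F_n,\widetilde\phi-\phi\rangle,\qquad D''=\sum_a\tr\big(\eta_{n+1}(a)\phi_a\big). \]
The term $D'$ is determined by the first $n$ factors, and $D''$ has conditional mean zero. Now $\tr(Q_{n+1}(a)\phi_a)$ is a quadratic form in the $a$th row of $X(n+1)$. Its conditional variance is
\[ \frac2\beta\tr\big(\Sigma_n(a)\phi_a\Sigma_n(a)\phi_a\big)+\sum_bs(a-b)^2\Big(\E|\omega_{n+1,a,b}|^4-1-\frac2\beta\Big)\big(\tr(Q_n(b)\phi_a)\big)^2. \]
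Summed over $a$, the first term equals $\frac{2h}\beta\int\tr(F_n\phi F_n\phi)\,dx$, up to an error of $L^1$ norm $O(hK^2A_n)$. By \eqref{eq:noise}, the sum of the second term has $L^1$ norm $O(W^{-1}K^2A_{n-1})$, with the convention $A_{-1}=1$. Moreover $\|D'\|_3\le ChK$ and $\|D''\|_3\le CKA_n^{1/2}$.

Both $\langle F_n,\phi\rangle$ and $\langle F_{n+1},\phi\rangle$ are nonnegative, and the third derivative of $e^{-x}$ is bounded on $[0,\infty)$. A second order Taylor expansion therefore gives (iii) with
\[ \kappa_n=C\big(h^{3/2}+hA_n+W^{-1}A_{n-1}+A_n^{3/2}\big). \]
By \eqref{eq:A}, $\sum_n\kappa_n=O(W^{-1})$.

\smallskip\noindent\emph{Windows.} Write $Q_M=\Sigma_{M-1}+\eta_M$. The noise contributes to \eqref{eq:window} a term of squared $L^2$ norm at most $CW^4A_{M-1}'\max\alpha$, which tends to $0$. The other term is $\sum_a\alpha(a)F_{M-1}(h(a-\mu M))$. Its $L^2$ distance from $F_{M-1}(x)$ tends to $0$ by (i) and (ii).
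\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compare}]
Let $\nu'=\sum_i\phi_i\delta_{x_i}$ with $\phi_i\in\cP$. Write each $\phi_i$ as a sum of $k$ matrices $v^*v$, and place the rows $v$ at distinct sites within $O(1)$ of $W^2x_i$. Proposition \ref{prop:gram} yields an approximate solution $G$ started from $\nu'$. Apply Proposition \ref{prop:duality} to $(F,G)$ and to $(\widetilde F,G)$. The Laplace transforms of the two tuples then differ by $o(1)$ at every point of $\cP^r$. Both tuples are tight by (i), and the claim follows by passing to convergent subsequences.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:vector}}

Take $k=1$, $U_0=u$ and $M=\lfloor tW^2\rfloor$. By Lemma \ref{lem:she}, Proposition \ref{prop:gram} and Corollary \ref{cor:compare}, $F_{M-1}$ converges to $\cZ(t,\cdot)$ in finite dimensional distributions. With \eqref{eq:window}, this proves the theorem at a single time.

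The measure $\sum_aQ_M(a)\delta_{h(a-\mu M)}$ converges to $\cZ(t,x)dx$, jointly with these point values. Indeed, its integral against a bounded Lipschitz function $\phi$ differs from $\langle F_{M-1},\phi\rangle$ by $O(h+A_{M-1}^{1/2})$ in $L^2$. By (ii), the latter is approximated by Riemann sums, uniformly for large $W$. The tails are negligible because the mean measures $\E F_{M-1}(x)dx$ are tight, by Chebyshev's inequality.

The statement at a single time holds for every convergent sequence of initial vectors. By Skorokhod's representation we may therefore apply it conditionally on the first $M$ factors, with $Y(M)u$, translated by $\lfloor\mu M\rfloor$, as the new initial vector. The Markov property of $\cZ$ and induction on the number of times finish the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:main}

Fix $t>0$ and distinct $x_1,\ldots,x_r$, and let $M=\lfloor tW^2\rfloor$. Given a complex band ensemble, a window $\alpha'$ at $0$, and windows $\alpha_i$ at $\mu M+W^2x_i$, define matrices $B_i$ by
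\[ (B_i)_{ab}:=W\sqrt{\alpha_i(a)}\,Y(M)_{ab}\sqrt{\alpha'(b)}. \]
By Lemma \ref{lem:walk}, $\E\tr B_i^*B_i\le C$. For the uniform windows on $I(0,0)$ and $I(t,x_i)$, the matrix $B_i$ is the block in the theorem multiplied by $W/\lfloor W\rfloor$. Let $y_j(B_i)$ be the $j$th largest squared singular value of $B_i$.

\smallskip\noindent\emph{Step 1: the asymptotic law of $(y_j(B_i))$ depends neither on the ensemble nor on the windows.} Let $g$ be an independent $\Z\times k$ array of standard complex Gaussians, and put $U_0(b)=\sqrt{\alpha'(b)}\,g(b)$. Since $\max\alpha'\to0$, the measure $\sum_bQ_0(b)\delta_{hb}$ converges in probability to $1_k\delta_0$, where $1_k$ is the identity matrix. Moreover
\[ \Gamma_i:=(B_ig)^*(B_ig)=W^2\sum_a\alpha_i(a)Q_M(a). \]
Pass to a subsequence along which the initial measures converge almost surely, and condition on $g$. Proposition \ref{prop:gram} and Corollary \ref{cor:compare} show that, for each $k$, the tuples $(\Gamma_1,\ldots,\Gamma_r)$ obtained from any two choices of ensemble and windows are asymptotically equal in law.

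The nonzero eigenvalues of $\Gamma_i/k$ are those of $B_igg^*B_i^*/k$. This is the sample covariance matrix of $k$ independent complex Gaussian vectors with covariance $B_iB_i^*$. Hence
\[ \E\Big[\big\|k^{-1}B_igg^*B_i^*-B_iB_i^*\big\|_{\mathrm{HS}}^2\,\Big|\,B_i\Big]=k^{-1}(\tr B_i^*B_i)^2. \]
By Weyl's inequality, the $j$th eigenvalue of $\Gamma_i/k$ is within $Ck^{-1/2}$ of $y_j(B_i)$ in $L^1$, uniformly in $W$. Letting $W\to\infty$ and then $k\to\infty$ completes this step.

\smallskip\noindent\emph{Step 2: the geometric ensemble.} For each $W$, choose $q$ so that the geometric profile has variance $W^2$. Its mean $\mu$ then satisfies
\[ q=\frac\mu{1+\mu},\qquad W^2=\mu(1+\mu), \]
and \eqref{eq:profile} holds. Let $n_i=\lfloor\mu M+W^2x_i\rfloor$, and take the windows
\[ \alpha'(b)=(1-q)q^{b-1}\1[b\ge1],\qquad\alpha_i(a)=(1-q)q^{n_i-a}\1[a\le n_i]. \]
By \eqref{eq:gauge} and $W^2(1-q)^2=q$, the matrix $B_i$ is $(1-q)^{M/2}q^{n_i/2}$ times the $n_i\times n_i$ corner of $T(M)\cdots T(1)$, padded with zeros. Thus
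\[ \log y_j(B_i)=\lambda_j(M,n_i)+M\log(1-q)+n_i\log q. \]

Apply Theorem \ref{thm:triangular} with $m=M$ and $\theta=\mu+\frac12$, so that $\theta\sim W$. Since $\theta^2\psi'(1+\theta)=\theta-\frac12+O(\theta^{-1})$, we have $n_0=\mu M+O(W)$. Also $\sigma^3\sim M/(2\theta^2)$. Hence $\sigma\to c_t$ and $\tau_i=x_i/(2c_t^2)$, so that $c_t\tau_i^2=x_i^2/(2t)$. The total centering is
\[ M\Big(\psi(1+\theta)-\log\big(\theta+\tfrac12\big)\Big)+n_i\Big(\frac1\theta+\log\frac{\theta-\frac12}{\theta+\frac12}\Big)
=\frac M{24\theta^2}-\frac{n_i}{12\theta^3}+o(1)\longrightarrow-\frac t{24}. \]
Here we used $\psi(y+\frac12)=\log y+\frac1{24y^2}+O(y^{-4})$. Therefore $\log y_j(B_i)\to\cH_j(t,x_i)$ jointly. By Step 1, the same holds for every complex band ensemble and every choice of windows. \qed

\subsection{Proofs of Theorem \ref{thm:coupling} and Corollary \ref{cor:rate}}

For $x\in\mathbb Q$, let $B(x)$ be the matrix of Section \ref{ssec:main} for the geometric ensemble, and write $y_j(x)$ for its squared singular values. Let $g$ be a single independent standard complex Gaussian vector. Expanding $g$ in the right singular vectors of $B(x)$ gives
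\[ Z_W(x):=\|B(x)g\|^2=\sum_jy_j(x)\,\se_j(x). \]
For each fixed $x$, the $\se_j(x)$ are independent standard exponential variables, and they are independent of all the matrices $B(x')$.

The argument of Step 1 with $k=1$, together with Lemma \ref{lem:she}, shows that $Z_W$ converges in finite dimensional distributions to the narrow wedge solution $\cZ(t,\cdot)$. By Step 2, $y_j(x)\to e^{\cH_j(t,x)}$. Take a subsequential limit in law of the countable family $(Z_W(x),y_j(x),\se_j(x))_{x,j}$. Both $\cZ(t,\cdot)$ and $\cA$ are continuous, so this defines a coupling of the two. In it, for each $x\in\mathbb Q$, the sequence $(\se_j(x))_j$ is i.i.d.\ exponential and independent of $\cA$. Passing to the limit in finite partial sums gives
\begin{equation}\label{eq:fatou}
\cZ(t,x)\ge\sum_{j\ge1}e^{\cH_j(t,x)}\se_j(x).
\end{equation}

The left side has mean $p_t(x)$. By \cite{Oko}, $\E\sum_je^{c\cA_j(0)}=e^{c^3/12}/(2\sqrt\pi\,c^{3/2})$ for $c>0$. So the right side has mean
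\[ e^{-\frac{x^2}{2t}-\frac t{24}}\,\frac{e^{t/24}}{2\sqrt{\pi t/2}}=p_t(x). \]
Hence \eqref{eq:fatou} is an equality almost surely, which proves \eqref{eq:conditional} for rational $x$.

Both sides of \eqref{eq:conditional} are continuous in $x$ as elements of $L^1(\Omega)$. For the right side, note that each $\cH_j(t,\cdot)$ is continuous and that $\E\sum_je^{\cH_j(t,x)}=p_t(x)$. Scheff\'e's lemma then makes $x\mapsto(e^{\cH_j(t,x)})_j$ continuous in $L^1(\Omega;\ell^1)$. This proves Theorem \ref{thm:coupling}.

For the corollary, the theorem and the stationarity of $\cA$ show that $c_t(\mathfrak h_t(\tau)-\cA_1(\tau)+\tau^2)$ has the law of
\[ \Delta_t:=\log\sum_{j\ge1}e^{c_t(\cA_j(0)-\cA_1(0))}\se_j. \]
For $t\ge2$ we have $c_t\ge1$, and therefore
\[ \log\se_1\le\Delta_t\le\log\sum_je^{\cA_j(0)}\se_j-\cA_1(0). \]
The sum on the right has finite mean, and $\cA_1(0)$ has all moments. So the $\Delta_t$ are dominated by a single variable with all moments, which gives the stated bound. Since $\cA_j(0)<\cA_1(0)$ for $j\ge2$, dominated convergence gives $\Delta_t\to\log\se_1$ in every $L^p$. Finally $\E\log\se_1=-\gamma$, where $\gamma$ is Euler's constant. The means of $\mathfrak h_t(\tau)$ and $\cA_1(\tau)-\tau^2$ thus differ by $(\gamma+o(1))/c_t$, and this bounds the $L^p$ distance from below in any coupling. \qed

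\end{document}
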